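# Anderson localization at all energies on finitely ramified graphs, for every single-site law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on a finitely ramified graph almost surely has an orthonormal basis of exponentially decaying eigenfunctions. The single-site law may be any probability measure other than a point mass. This proves a conjecture of Shou, Wang and Zhang for the Sierpiński gasket and all Sierpiński simplex graphs, including Bernoulli potentials at arbitrarily weak disorder.

## 1. Introduction

### The problem and previous results

Let $H=-\Delta+V$ on a graph, where the $V_x$ are independent with common law $\mu$. Shou, Wang and Zhang [SWZ, Conjecture 1.6] conjectured that on every Sierpiński simplex graph, and for every non-degenerate $\mu$, the operator $H$ has a complete basis of exponentially localized eigenfunctions. The best previous results I know of are these.

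- For regular $\mu$ and large disorder, localization holds on every graph of bounded degree (Aizenman–Molchanov [AM]).
- Molchanov and Zheng [MZ] proved Simon–Spencer type theorems and localization on "non-percolating" graphs, including the gasket, using belts of large potential values.
- On the gasket, for $\mu$ with bounded density and compact support, localization holds near the bottom of the spectrum [SWZ].
- Singular laws are covered at all energies on $\mathbb Z$ [CKM] and on strips [KLS] under a moment condition, which is weakened on $\mathbb Z$ in [H].
- For Bernoulli laws on $\mathbb Z^d$, localization holds near the spectral edge [DS, LZ, LLZ].

The results for singular laws use transfer matrices or unique continuation. The gasket has finitely supported eigenfunctions, so unique continuation fails. If $\mu$ has an atom, the Wegner estimate fails as well.

### The result

Write $d$ for the graph distance and $B(S,r)$ for the closed $r$-neighbourhood of $S$.

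**Definition.** An infinite connected graph $\Gamma$ is *finitely ramified* if there are an integer $k\ge2$ and connected sets $N_n(x)$, for $x\in\Gamma$ and $n\ge1$, such that:

- **(F1)** $N_n(x)$ contains $B(x,1)$ and has at most $k^n$ vertices, and at most $k$ edges leave it.
- **(F2)** If $N_n(x)\cap N_n(y)\ne\emptyset$, then $N_n(y)\subset N_{n+1}(x)$.

Section 2 shows that this covers the Sierpiński simplex graphs, the lattices of connected post-critically finite (p.c.f.) self-similar sets, and strips.

Let $H_0$ be a real symmetric matrix on $\Gamma$ with finitely many distinct entries and with $H_0(x,y)=0$ when $d(x,y)>1$. The Laplacian is an example. Put $H=H_0+V$ and
$$Q_I(x,y)=\sup\{|\langle\delta_x,f(H)\delta_y\rangle| : f \text{ Borel},\ |f|\le 1_I\}.$$

**Theorem 1.** *Let $\Gamma$ be finitely ramified, and let $\mu$ be any probability measure on $\mathbb R$ other than a point mass.*

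**(a)** *Almost surely, $\ell^2(\Gamma)$ has an orthonormal basis of eigenfunctions of $H$, each decaying exponentially in the graph distance.*

**(b)** *There is a deterministic closed countable set $\mathcal E$, empty if $\operatorname{supp}\mu$ is uncountable, with the following property. For each compact $I\subset\mathbb R\setminus\mathcal E$ there are $c,C>0$ such that*
$$\mathbb P\big(Q_I(x,y)>Ce^{-cr}\big)\le Ce^{-c\log^2r},\qquad r=d(x,y)\ge1 .$$
*In particular, for every $p>0$,*
$$\sup_x\ \mathbb E\sup_t\sum_y d(x,y)^p\,|\langle\delta_y,e^{-\mathrm itH}1_I(H)\delta_x\rangle|^2<\infty .$$

**(c)** *For each fixed $E$, almost surely the finitely supported eigenfunctions are dense in $\ker(H-E)$.*

Part (a) contains the conjecture of [SWZ]. It needs no moment assumption, which to my knowledge is new even on $\mathbb Z$. The proof gives no effective localization length, and it does not apply to infinitely ramified graphs such as $\mathbb Z^2$.

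### Method

The starting point is Sabot's description [S] of a cell by the Lagrangian space of boundary data of its solutions. Gluing cells is a symplectic reduction. This map is singular exactly where there is a solution invisible from the boundary, but it lifts to a *linear* map in Plücker coordinates. We use these ideas in matrix form.

- By linearity, second moments of Plücker coordinates depend only on the mean and variance of the potential. A weak Bernoulli potential can therefore be exchanged for one with very high barriers (Lemma 4).
- Over a suitable valued field, the expected multiplicity of the singularity halves with each layer of random sites (Lemma 3). This replaces the Wegner estimate.

Several other ideas are borrowed. Barriers go back to Simon–Spencer [SS], Bernoulli decompositions to [AGKW], and the change of valuation to Tits [T]. The cancellation procedure in Section 4 is modelled on Gouëzel's pivoting [G]. Section 5 uses a two-box argument as in [DK] and a path count as in [CGGK].

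## 2. Preliminaries

### Examples

On a strip, let $N_n(x)$ consist of the columns within distance $3^n$ of $x$.

For self-similar lattices, suppose that for each $j\ge0$ the graph is covered by connected *$j$-cells* of at most $C^{j+1}$ vertices. A *string* is a sequence of cells in which consecutive cells meet. Assume:

- Each edge lies in a $0$-cell, and each $j$-cell lies in a $(j+1)$-cell.
- Each vertex lies in boundedly many $j$-cells.
- A $j$-cell meets the other $j$-cells only in its *boundary points*, whose number is bounded.
- For some $q$, two distinct boundary points of a $(j+q)$-cell are never joined by a string of at most six of its $j$-cells.

Let $N_n(x)$ be the set of points joined to $x$ by a string of at most two $qn$-cells. Then (F1) is clear. In (F2), each point of $N_n(y)$ is joined to $x$ by a string of at most six $qn$-cells. Take a shortest one, and group consecutive cells lying in the same $q(n+1)$-cell. A middle group would join two distinct boundary points, so there are at most two groups. This proves (F2).

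For Sierpiński simplex graphs, take the simplices of side $2^j$ and $q=3$. For the p.c.f. lattices of [S, §5.1], the second condition holds because the critical set is finite, and the last because the defining maps are contractions.

### Chains

Conditions (F1) and (F2) give $B(N_n(x),1)\subset N_{n+1}(x)$ and, by induction,
$$B(x,2^{n-1})\subset N_n(x)\subset B(x,k^n-1).$$
So balls grow polynomially, uniformly in the centre.

For a finite set $Y$, let $\Sigma(Y)$ consist of both endpoints of all edges leaving $Y$, and let $\partial Y=Y\cap\Sigma(Y)$. Put $b=k^2$. A *chain* is a sequence of finite sets $X_1,\dots,X_m$, each left by at most $b$ edges, with $B(X_l,1)\subset X_{l+1}$. We write $\Sigma_l=\Sigma(X_l)$ and $[i,j]=X_j\setminus X_i$. Then
$$|\Sigma_l|\le 2b,\qquad B(\Sigma_l,r)\subset[l-r-1,\,l+r+1].$$

**Lemma 2.** *For $n\ge3$ there is a chain $\mathcal F_n(x)$ of length $(n-1)(n-2)/2$ whose members contain $x$ and lie in $N_{n-1}(x)$. Moreover $\mathcal F_n(x)\subset\mathcal F_{n+1}(x)$.*

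*Proof.* For $1\le i\le j\le n-2$ put
$$X_{j,i}=N_j(x)\cup\bigcup_{u\in\partial N_j(x)}N_i(u),$$
ordered lexicographically. An edge leaving $X_{j,i}$ leaves some $N_i(u)$, so there are at most $k^2$ such edges. Also $B(X_{j,i},1)\subset X_{j,i+1}$ for $i<j$. Finally $X_{j,j}\subset N_{j+1}(x)$ and $B(N_{j+1}(x),1)\subset X_{j+1,1}$. ∎

### Absorbing boundary conditions

Rescale so that $\sum_y|H_0(x,y)|\le1$ for all $x$. Write $H_Y$ for the restriction of $H$ to $Y$, $\|\psi\|_S$ for the $\ell^2$ norm on $S$, and $G(S,S')$ for a block of a matrix $G$.

Let $W\subset Y$ and $\operatorname{Im}z>0$. The matrix $G=(H_Y-\mathrm i1_W-z)^{-1}$ is symmetric, and $\operatorname{Im}G=G(1_W+\operatorname{Im}z)G^*$. Hence
$$\|G(S,W)\|^2\le\|G(S,S)\|\quad\text{for all }S\subset Y. \tag{1}$$
In particular $\|G(W,W)\|\le1$.

Let $D=\det G^{-1}$. The determinant $D$ and the cofactors $D\,G(u,w)$ are Plücker coordinates of the graph of $G^{-1}$. They are affine in each $V_y$, and
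$$\partial D/\partial V_y=D\,G(y,y). \tag{2}$$

Put $K_Y=H_Y-\mathrm i1_{\partial Y}$. If $(H-z)\psi=f$ on $Y$, then
$$(K_Y-z)(\psi|_Y)=f+g,\qquad \operatorname{supp}g\subset\partial Y,\quad \|g\|\le2\|\psi\|_{\Sigma(Y)}. \tag{3}$$

For $j\ge i+2$, the boundary of $[i,j]$ has two parts, $\partial^-\subset\Sigma_i$ and $\partial^+\subset\Sigma_j$. The bound in (3) holds for each part separately. No term arises on a part where $\psi$ already satisfies the absorbing condition. Define the *transmission*
$$T_{ij}=\big\|(K_{[i,j]}-z)^{-1}(\partial^+,\partial^-)\big\|_{\rm HS}.$$
By (1), $T_{ij}^2\le b$.

### Admissible energies and bits

Call $E_0\in\mathbb R$ *admissible* if there are distinct $v_0,v_1\in\operatorname{supp}\mu$ such that $E_0-v_0$ is transcendental over the field $\mathbb F$ generated by $v_1-v_0$ and the entries of $H_0$.

All but countably many energies are admissible. If $\operatorname{supp}\mu$ is uncountable, all are: choose $v_0,v_1$ algebraically independent over the field generated by $E_0$ and the entries.

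Fix an admissible $E_0$, and shift energies so that $v_0=0$ and $v_1=\lambda\ne0$. Realize the potential as $V_y=V_y^{\xi_y}$. Here $V^0,V^1$ are independent copies of the potential, and the $\xi_y$ are independent fair bits.

A number $\delta\le\min(1,|\lambda|/4)$ will be chosen below. Call $y$ *active* if $|V^0_y|<\delta$ and $|V_y^1-\lambda|<\delta$. This event has positive probability. At an active site,
$$\sigma_y:=\tfrac12|V_y^1-V_y^0|\ \ge\ \sigma:=|\lambda|/4 .$$
Let $\mathbb D=\{z:|z-E_0|<\delta,\ \operatorname{Im}z>0\}$.

The number $\delta$ will depend only on $\Gamma$, $E_0$, $\lambda$ and a finite subset of $\mathbb F$ containing the entries of $H_0$. The constants $c,C$, which may change from line to line, depend only on these data and on a lower bound for the probability that a site is active.

## 3. Resonances and barriers

**Lemma 3.** *For each $\varepsilon>0$ there are $R,M,\delta$ with the following property. Let $|S|\le4b$, let $Y\supset B(S,R)$ be finite, and let $W\subset Y\setminus B(S,R)$ and $z\in\mathbb D$. Fix everything except the bits in $B(S,R)$, and suppose all sites of $B(S,R)$ are active. Then $G=(H_Y-\mathrm i1_W-z)^{-1}$ satisfies*
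$$\mathbb P\big(\|G(S,S)\|>M\big)\le\varepsilon .$$

*Proof.* Choose $R$ with $4b\sup_x|B(x,R)|\,2^{-R}\le\varepsilon$. Let $S_r$ be the set of vertices at distance $r$ from $S$. Restrict $G^{-1}$ to the vertices at distance at least $r$ from $S$, invert, and let $g_r$ be the $S_r\times S_r$ block.

Then $g_0=G(S,S)$. Each $g_r$ is symmetric, invertible, and independent of the bits in $S_0,\dots,S_{r-1}$. For $r<R$, the Schur complement formula gives
$$g_r^{-1}=H_{S_r}-z-h_rg_{r+1}h_r^{T},\qquad h_r=H_0(S_r,S_{r+1}). \tag{4}$$

Suppose that for every large integer $p$ there is a counterexample with $M=p$ and $\delta=1/p$. Label the vertices of $B(S,R)$ and pass to a subsequence. We may then assume that the sets $S_r$, the matrix $H_0$ on their union, and the set $\Omega$ of bit strings with $\|g_0\|>p$ do not depend on $p$. We have $\mathbb P(\Omega)>\varepsilon$.

*A valuation.* Let $\mathbb K$ be the ultrapower of $\mathbb C$ along a non-principal ultrafilter on these $p$. The sequences $z$, $V_y^0$, $V^1_y$ and $g_r$ define elements and matrices over the field $\mathbb K$, and (4) still holds.

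The degree valuation of $\mathbb F(E_0)$ extends to $\mathbb C$ by Chevalley's extension theorem. So $\mathbb C$ has a valuation ring $\mathcal O_0$ containing $\mathbb F$ but not $E_0$. Let $\mathcal O\subset\mathbb K$ consist of the elements whose ultralimit is finite and lies in $\mathcal O_0$. This ring contains $a$ or $a^{-1}$ for every $a\neq0$, so it is a valuation ring. Let $\mathfrak m$ be its maximal ideal.

The entries of $H_0$ and the elements $V_y^0,V^1_y$ lie in $\mathcal O$. Each $V_y^1-V_y^0$ is a unit, and $z^{-1}\in\mathfrak m$. For bit strings in $\Omega$, some entry of $g_0$ is not in $\mathcal O$.

*The multiplicity of the singularity.* Let $\mathcal K_r$ be the reduction modulo $\mathfrak m$ of
$$\{\psi\in\mathcal O^{S_r}: g_r^{-1}\psi\in\mathfrak m^{S_r}\},$$
and let $n_r=\dim\mathcal K_r$. Gaussian elimination, pivoting on an entry that divides all the others, gives $g_r^{-1}=U\operatorname{diag}(d_i)U'$ with $U,U'$ invertible over $\mathcal O$. Then $n_r=\#\{i:d_i\in\mathfrak m\}$, and so
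$$g_r=(\text{a matrix over }\mathcal O)+(\text{a matrix of rank }n_r). \tag{5}$$

Let $r<R$ and fix the bits in $S_{r+1},\dots,S_R$. Let $\mathcal R$ be the image under $h_r$ of the range of the second summand of $g_{r+1}$ in (5). If $\psi$ represents an element of $\mathcal K_r$, then (4) gives $z\psi\in\mathcal O^{S_r}+\mathcal R$. Hence $\psi\in\mathfrak m^{S_r}+\mathcal R$.

Thus $\mathcal K_r$ lies in the reduction $\overline{\mathcal R}$ of $\mathcal R\cap\mathcal O^{S_r}$. This space does not depend on the bits in $S_r$. Its dimension is at most $n_{r+1}$, because vectors with independent reductions are independent. Choose a set $J$ of at most $n_{r+1}$ coordinates that determine the vectors of $\overline{\mathcal R}$. Then
$$n_r\le\#\{y\in J:\ \text{some vector of }\mathcal K_r\text{ is nonzero at }y\}.$$

Take two bit strings that differ only at $y\in J$, and representatives $\psi,\psi'$ of vectors in the two corresponding spaces $\mathcal K_r$. Symmetry of $g_r^{-1}$ gives
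$$(V_y^1-V_y^0)\,\psi(y)\psi'(y)\in\mathfrak m .$$
So $y$ is counted for at most one of the two strings. Therefore $\mathbb En_r\le\frac12\mathbb En_{r+1}$, and $\mathbb En_0\le2^{-R}|S_R|\le\varepsilon$. But (5) shows that $n_0\ge1$ on $\Omega$, a contradiction. ∎

**Lemma 4.** *For each $\eta>0$ there is $\ell$ with the following property. Let $z\in\mathbb D$ and $j=i+\ell$ in a chain. Suppose all sites of the core*
$$\mathcal C=\bigcup_{i+4\le l\le j-4}B(\Sigma_l,1)$$
*are active. Then, whatever the potential elsewhere, some choice of the bits in $\mathcal C$ gives $T_{ij}\le\eta$.*

*Proof.* Take $\ell=4h+4$. For $1\le r\le h$ put $S_r=\Sigma_{i+4r}$ and $S_r'=B(S_r,1)\setminus S_r$. These $2h$ sets are disjoint. Let $G=(K_{[i,j]}-z)^{-1}$, $D=\det G^{-1}$ and $T=T_{ij}$. It suffices to show that
$$\frac{\mathbb E\,|D|^2T^2}{\mathbb E\,|D|^2}\le\eta^2, \tag{6}$$
where the average is over the bits in $\mathcal C$.

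On $\mathcal C$ write $V_y=\frac12(V_y^0+V_y^1)+U_y$, so that $U_y=\pm\sigma_y$. Both $|D|^2$ and $|D|^2T^2$ have degree at most two in each $U_y$. So (6) depends only on the means and variances of the independent variables $U_y$.

For $y\in\bigcup_r S_r$ we therefore change the law of $U_y$. It now equals each of $\pm a$ with probability $\sigma_y^2/(2a^2)$, and $0$ otherwise, where $a$ is large. Let $\tilde{\mathbb P}$ have density $|D|^2/\mathbb E|D|^2$ with respect to the new product law. The left side of (6) is $\tilde{\mathbb E}T^2$.

Fix all variables except $U_y$, and write $D=\alpha+\beta U_y$. The average of $|D|^2$ over $U_y$ is $|\alpha|^2+\sigma_y^2|\beta|^2$. Using (2), we get
$$\tilde{\mathbb E}\big(|G(y,y)|^2\mid\text{others}\big)=\frac{|\beta|^2}{|\alpha|^2+\sigma_y^2|\beta|^2}\le\sigma^{-2}\qquad(y\in S_r'), \tag{7}$$
$$\tilde{\mathbb P}\big(U_y\ne0\mid\text{others}\big)=\frac{\sigma_y^2}{a^2}\cdot\frac{|\alpha|^2+a^2|\beta|^2}{|\alpha|^2+\sigma_y^2|\beta|^2}\ge\frac{\sigma^2}{a^2}\qquad(y\in S_r). \tag{8}$$

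Let $A_r$ be the event that $U_y\ne0$ for all $y\in S_r$. Take $u\in\partial^-$ and $\psi=G\delta_u$. Pair the equation for $\psi$ with $1_{[i+4r,j]}\psi$ and take imaginary parts. This gives $\|\psi\|_{\partial^+}\le\|\psi\|_{S_r}$.

On $A_r$ we have $\|(H_{S_r}-z)^{-1}\|\le2/a$, so $\|\psi\|_{S_r}\le(2/a)\|\psi\|_{S_r'}$. Summing over $u$ and using (1),
$$T^2\le\frac4{a^2}\sum_{y\in S_r'}|G(y,y)|\quad\text{on }A_r. \tag{9}$$

Let $q_r$ be the $\tilde{\mathbb P}$-probability of $A_r$ given the variables in $S_1,\dots,S_{r-1}$. By (8), $q_r\ge q:=(\sigma/a)^{4b}$. Put
$$Z=\frac1h\sum_{r=1}^h \frac{1_{A_r}}{q_r}.$$
The variables $1_{A_r}/q_r-1$ are martingale differences, so $\tilde{\mathbb E}(Z-1)^2\le1/(hq)$. Also $1_{A_r}/q_r$ has mean one and does not involve the variables in $S_r'$. Hence (7) and (9) give $\tilde{\mathbb E}(T^2Z)\le C/a^2$. Since $T^2\le b$,
$$\tilde{\mathbb E}T^2\le \frac C{a^2}+\frac b{\sqrt{hq}}.$$
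Choose first $a$ and then $h$ large. ∎

A resonance next to a barrier can restore transmission. The next lemma shows that boundedly many bits suffice to prevent this.

**Lemma 5.** *There is $C_1=C_1(b,\lambda)$ with the following property. Let $z\in\mathbb D$, let $i<i'<j'<j$ have gaps at least $2$, and let all sites of $F=\Sigma_{i'}\cup\Sigma_{j'}$ be active. Suppose $T_{i'j'}\le\eta$ when the potential on $F$ is set to zero. Then some choice of the bits in $F$ gives $T_{ij}\le C_1\eta$.*

*Proof.* Let $G=(K_{[i,j]}-z)^{-1}$, and choose the bits in $F$ to maximize $|\det G^{-1}|$. By (2), flipping the bit at $y$ multiplies the determinant by $1\pm2\sigma_yG(y,y)$. So $|G(y,y)|\le1/\sigma$ on $F$.

Take $u\in\partial^-[i,j]$ and $w\in\partial^+[i,j]$, and put $\psi=G\delta_u$ and $\phi=G\delta_w$. By (1), $\|\psi\|_F$ and $\|\phi\|_F$ are bounded.

Let $G'$ be $(K_{[i',j']}-z)^{-1}$ with zero potential on $F$. On $[i',j']$ we have $\psi=G'(f_-+f_+)$ and $\phi=G'(g_-+g_+)$, with $f_\pm,g_\pm$ supported on $\partial^\pm[i',j']$. Explicitly,
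$$f_-(y')=-(\mathrm i+V_{y'})\psi(y')-\sum_{y\in X_{i'}}H_0(y',y)\psi(y),$$
and similarly for the other three. All four norms are bounded in terms of $b$ and $\lambda$.

Green's identity on $[i,i']$, which is conservation of the symplectic form, gives
$$G(u,w)=\sum_{y\in X_{i'},\,y'\notin X_{i'}}H_0(y,y')\big(\phi(y)\psi(y')-\psi(y)\phi(y')\big)=\phi^Tf_--\psi^Tg_- .$$
Since $G'$ is symmetric, this equals $g_+^TG'f_--f_+^TG'g_-$, which is $O(\eta)$. ∎

## 4. The estimate at a fixed energy

**Proposition 6.** *There are $\delta,c,C>0$ with the following property. Let $X_1,\dots,X_m$ be a chain, let $Y\supset X_m$ be finite, and let $W\subset Y\setminus X_m$ and $z\in\mathbb D$. Fix the potential outside $X_m$ arbitrarily. With probability at least $1-Ce^{-cm}$, there is $l<m$ such that $G=(H_Y-\mathrm i1_W-z)^{-1}$ satisfies*
$$\|G(\Sigma_l,\Sigma_l)\|\le C,\qquad\|G(\Sigma_l,W)\|\le Ce^{-cm}.$$

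*Proof.* We may assume $m$ is large. Choose constants in this order:

1. $\gamma=2^{-4b-1}$, and $\varepsilon$ with $8\varepsilon^{\gamma/4}\le\frac12$;
2. $R,M,\delta$ from Lemma 3;
3. $\eta$ with $(1+2M)C_1\eta\le\frac18$;
4. $\ell$ from Lemma 4.

*Step 1: gates.* A *gate* consists of indices $i<i'<j'<j$ with $i'-i=j-j'=R+2$ and $j'-i'=\ell$. It has four disjoint sets of special sites, all of bounded size:

- the two *collars* $B(\Sigma_i,R)$ and $B(\Sigma_j,R)$, which do not meet $[i',j']$;
- the set $F=\Sigma_{i'}\cup\Sigma_{j'}$;
- the core of $[i',j']$.

Place at least $cm$ gates so that their slabs $[i-R-1,j+R+1]$ are disjoint and lie in $[1,m]$.

Call a gate *ready* if all its special sites are active and $T_{i'j'}\le\eta$ with zero potential on $F$. By Lemma 4, gates are ready independently, with probabilities bounded below. So, outside an event of probability $Ce^{-cm}$, at least $h=\lfloor c_1m\rfloor$ gates are ready, for some constant $c_1>0$.

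Readiness does not involve the bits in the collars or in the sets $F$. Condition on all other variables, and label the first $h$ ready gates $1,\dots,h$. Let $i_t,j_t$ be the outer indices of gate $t$.

Call gate $t$ *opaque* if $T_{i_tj_t}\le C_1\eta$. By Lemma 5, these gates are opaque independently with probability at least $2\gamma$. So at least $\gamma h$ of them are opaque, except with probability $e^{-\gamma h/4}$.

*Step 2: cancelling resonant pairs.* For $s<t$ in $\{0,1,\dots,h,\infty\}$ with $(s,t)\neq(0,\infty)$, define
$$Y_{st}=X_{j_t}\setminus X_{i_s},\qquad S_{st}=\Sigma_{j_s}\cup\Sigma_{i_t}.$$
The conventions are $X_{i_0}=\emptyset$, $X_{j_\infty}=Y$ and $\Sigma_{j_0}=\Sigma_{i_\infty}=\emptyset$.

For $t<\infty$, let $G_{st}=(K_{Y_{st}}-z)^{-1}$. For $t=\infty$, use absorption on $(\Sigma_{i_s}\setminus X_{i_s})\cup W$ instead. Say that $(s,t)$ *passes* if $\|G_{st}(S_{st},S_{st})\|\le M$, and *fails* otherwise.

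Start with the list $(0)$ and go through the opaque gates $t$ in increasing order. Let $s$ be the current last entry of the list.

- If $(s,t)$ passes, append $t$.
- If $(s,t)$ fails, discard $t$, and also remove $s$ unless $s=0$.

At the end, keep removing the last entry $s$ as long as $s\ne0$ and $(s,\infty)$ fails.

There are at most $2h$ tests. A run is determined by the set of opaque gates and the test outcomes, so there are at most $8^h$ possible runs.

Fix a run with $f$ failures. After $(s,t)$ fails, no gate from $s$ to $t$ inclusive is used again. So the set $B(S_{st},R)$ of a failed test is disjoint from the regions $Y_{s't'}$ of all earlier failed tests. Condition on the bits outside this set and apply Lemma 3, starting with the last failure. The probability that all $f$ prescribed pairs fail is then at most $\varepsilon^f$.

Hence there are fewer than $\gamma h/4$ failures, except with probability $8^h\varepsilon^{\gamma h/4}\le2^{-h}$. Each failure costs at most two gates. We are left with opaque gates $t_1<\dots<t_q$, where $q\ge\gamma h/2$. With $t_0=0$ and $t_{q+1}=\infty$, every pair $(t_r,t_{r+1})$ passes.

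*Step 3: decay.* Write $Y_r,S_r,G_r$ for the objects attached to $(t_r,t_{r+1})$.

Let $r\ge1$, let $f$ be a unit vector supported on $S_r$, and put $\phi=G_rf$. Apply (3) on the slab $[i,j]$ of gate $t_r$. The source is supported on $\Sigma_j$ and has norm at most $1+2M$. So
$$\|\phi\|_{\partial^-[i,j]}\le(1+2M)C_1\eta\le\tfrac18 .$$
By symmetry of $G_r$, its block between $S_r$ and the inner boundary of $Y_r$ has norm at most $\frac18$. If $r<q$, the same holds for the outer boundary of $Y_r$.

Now let $\psi=Gf$ for any $f$. Put $a_r=\|\psi\|_{S_r}$, $a_{-1}=a_{q+1}=0$ and $\beta_r=\|G_r(f|_{Y_r})\|_{S_r}$. The cuts bounding $Y_r$ lie in $S_{r-1}$ and $S_{r+1}$. So (3) on $Y_r$ gives
$$a_r\le\tfrac14(a_{r-1}+a_{r+1})+\beta_r .$$
Iterating, $a_0\le\sum_r2^{1-r}\beta_r$.

Take $l=i_{t_1}$, so that $S_0=\Sigma_l$. If $f$ is a unit vector on $\Sigma_l$, then $\beta_0\le M$, $\beta_1\le\frac18$, and the other $\beta_r$ vanish. If $f$ is a unit vector on $W$, then $\beta_q\le\sqrt M$ by (1), and the other $\beta_r$ vanish. Both bounds follow. ∎

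## 5. Estimates on eigenfunctions

In this section we make two additional assumptions, which are removed in Section 6:

- $\mu$ has no atoms;
- $H_0=1_\Lambda H_01_\Lambda$ for some finite set $\Lambda$.

No constant will depend on $\Lambda$ or on a modulus of continuity of $\mu$.

A nonzero polynomial in finitely many $V_y$ is now almost surely nonzero. Applied to discriminants, this shows that almost surely $H$ has simple eigenvalues. It has an orthonormal basis of finitely supported eigenfunctions. Also, for each fixed $E$, almost surely all the matrices $K_Y-E$ are invertible.

Let $I=[E_0-\delta/2,E_0+\delta/2]$. In this section, an *eigenfunction* is a normalized eigenfunction $\psi$ with eigenvalue $E\in I$. Put
$$u_n(x)=\min_{X\in\mathcal F_n(x)}\|\psi\|_{\Sigma(X)} .$$
Then $u_{n+1}\le u_n\le1$.

An eigenfunction may be large inside a cut on which it is small, so $u_n(x)$ alone does not control $\psi(x)$. A ratio of two such quantities does.

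**Lemma 7.** *If $N_n(x)\cap N_n(w)=\emptyset$, then with probability at least $1-Ce^{-cn^2}$ every eigenfunction satisfies*
$$|\psi(x)|\,u_n(w)\le Ck^nu_n(x).$$

*Proof.* Condition on the potential outside $N_n(w)$. This fixes the eigenvalues $\zeta$ of the matrices $K_X$ for $X\in\mathcal F_n(x)$. There are at most $n^2k^n$ of them, and $\operatorname{Im}\zeta\le0$.

For each $\zeta$ with $\bar\zeta\in\mathbb D$, apply Proposition 6 to $\mathcal F_n(w)$, with $z=\bar\zeta$, $Y=\Lambda\cup N_n(w)$ and $W=\emptyset$. Outside an event of probability $Ce^{-cn^2}$, each such $\zeta$ has a cut $\Sigma$ of this chain with $\|(H-\bar\zeta)^{-1}(\Sigma,\Sigma)\|\le C$. The spectral theorem gives
$$\operatorname{Im}(H-\bar\zeta)^{-1}\ge\frac{|\operatorname{Im}\zeta|}{|\zeta-E|^2}\,\psi\psi^* .$$
Therefore every eigenfunction satisfies
$$\frac{|\operatorname{Im}\zeta|}{|\zeta-E|^2}\,u_n(w)^2\le C. \tag{10}$$
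For all other $\zeta\ne E$, the bound (10) is trivial, since $\zeta$ is real or $|\zeta-E|\ge\delta/2$.

Let $X$ attain the minimum $u_n(x)$. Suppose first that $G=(K_X-E)^{-1}$ exists. Then we have the time-delay identity
$$\|G1_{\partial X}\|_{\rm HS}^2=\operatorname{Im}\operatorname{tr}G=\sum_{\zeta}\frac{|\operatorname{Im}\zeta|}{|\zeta-E|^2},$$
where the sum is over the eigenvalues of $K_X$ with multiplicity. By (3), $|\psi(x)|\le2\|G1_{\partial X}\|_{\rm HS}\,u_n(x)$. The claim now follows from (10).

If instead $E$ is an eigenvalue of $K_X$, its eigenvector vanishes on $\partial X$. Extended by zero, it is an eigenfunction of $H$, so by simplicity it is a multiple of $\psi$. Then $u_n(w)=0$. ∎

**Lemma 8.** *Let $L$ be a large integer, let $n_*=\lfloor\log_kL\rfloor-4$, and let $d(x_1,x_2)>6L$. With probability at least $1-Ce^{-c\log^2L}$, every eigenfunction satisfies, for $v=x_1$ or for $v=x_2$,*
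$$u_{n_*}(v)\le e^{-cL}\max_{w\in B(v,2L)}u_{n_*}(w). \tag{11}$$

*Proof.* *Step 1: a local inequality.* Given $y$ and $n$, consider the sets
$$Y=N_n(y)\cup\bigcup_wX^w,\qquad X^w\in\mathcal F_{n+1}(w).$$
Here $w$ runs over the at most $k$ vertices outside $N_n(y)$ that are adjacent to it. There are at most $n^{2k}$ such sets $Y$. Each satisfies
$$Y\subset N_{n+1}(y),\qquad\partial Y\cap N_n(y)=\emptyset,\qquad\Sigma(Y)\subset\bigcup_w\Sigma(X^w).$$

Call $(y,n)$ *good* at $E$ if for each such $Y$ there is $X\in\mathcal F_n(y)$ with
$$\big\|\operatorname{adj}(K_Y-E)(\Sigma(X),\partial Y)\big\|_{\rm HS}<\frac1{4k}|\det(K_Y-E)|. \tag{12}$$
Otherwise call it *bad*. Apply Proposition 6 with $W=\partial Y$ and let $z\to E$. By Fatou's lemma, for $n_0$ large,
$$\mathbb P\big((y,n)\text{ is bad at }E\big)\le e^{-cn^2}\qquad(E\in I,\ n\ge n_0). \tag{13}$$

Suppose $(y,n)$ is good at the eigenvalue of $\psi$. Choose each $X^w$ to attain $u_{n+1}(w)$. Then (3) and (12) give a vertex $y'$ with
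$$d(y,y')\le k^n,\qquad u_n(y)\le\tfrac12u_{n+1}(y'). \tag{14}$$

*Step 2: regular vertices.* Fix $E\in I$. Let $Z_j$ be the union of the balls $B(w,k^{j+2})$ over all bad pairs $(w,j)$, and let $Z=\bigcup_{j=n_0}^{n_*}Z_j$. Call $v$ *regular* at $E$ if:

1. $(w,n_*)$ is good for all $w\in B(v,2L)$;
2. every self-avoiding path with $L$ vertices starting at $v$ has at least $L/2$ vertices outside $Z$.

Regularity depends only on the potential in $B(v,3L)$. We claim that
$$\mathbb P(v\text{ is not regular at }E)\le Ce^{-c\log^2L}. \tag{15}$$

For condition 1 this follows from (13). If condition 2 fails, some such path has at least $2^{-j}L$ vertices in $Z_j$, for some $j$. The event $\{y\in Z_j\}$ has probability at most $e^{Cj-cj^2}$ and depends only on the potential in $B(y,k^{j+3})$.

By polynomial growth, for a constant $C_0$ we can select $t=\lceil e^{-C_0j}L\rceil$ of these vertices at mutual distances greater than $2k^{j+3}$. List them in path order as $y_1,\dots,y_t$, and put $y_0=v$. Then $\sum_i d(y_{i-1},y_i)\le L$. The number of sequences with this property is at most
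$$e^t\Big(\sup_y\sum_we^{-t\,d(y,w)/L}\Big)^t\le e^{Cjt}.$$
By independence, the probability for this $j$ is at most $e^{(Cj-cj^2)t}$. This is at most $e^{-cj^2t/2}$ once $n_0$ is large.

Finally $j^2t\ge c\log^2L$, because either $j\ge(\log L)/(2C_0)$ or $t\ge\sqrt L$. Summing over $j$ proves (15).

*Step 3: all energies at once.* Consider the set of $E\in I$ at which $v$ is not regular. By (12), it is formed by unions and intersections from at most $L^C$ sets $\{P\ge0\}$, where the $P$ are real polynomials of degree at most $L^C$. So it is a union of at most $L^{C'}$ closed intervals, some possibly single points.

The two sets for $x_1$ and $x_2$ are independent. If they meet, then the left endpoint of an interval of one lies in the other. By (15), this has probability at most $2L^{C'}\cdot Ce^{-c\log^2L}$. So, with the required probability, at every $E\in I$ one of $x_1,x_2$ is regular.

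*Step 4: regularity implies (11).* Let $v$ be regular at the eigenvalue of $\psi$. For $y\in B(v,2L)$ and $n_0\le n\le n_*$, call $(y,n)$ *safe* if $(w,j)$ is good whenever
$$n\le j\le n_*\quad\text{and}\quad d(y,w)\le k^j-k^n .$$
Safe pairs are good, and every $(y,n_*)$ is safe. If $(y,n)$ is safe and $y'\in B(v,2L)$ satisfies $d(y,y')\le k^n$, then $(y',\min(n+1,n_*))$ is safe.

Let $n(y)$ be the least safe level at $y$, and put $U(y)=u_{n(y)}(y)$. By (14), from each $y\in B(v,L)$ we can step to a vertex $y'$ with
$$d(y,y')\le k^{n(y)},\qquad U(y)\le\tfrac12U(y').$$
Start at $v$ and step until leaving $B(v,L)$. If this never happens, then $U(v)=0$ and (11) holds.

Otherwise, join successive points by geodesics. If $n(y)>n_0$, there is a bad pair $(w,j)$ with $n(y)-1\le j\le n_*$ and $d(y,w)\le k^j$. The geodesic of that step then lies in $Z_j$. The union of all the geodesics contains a self-avoiding path with $L$ vertices starting at $v$. By condition 2, there are therefore at least $L/(2k^{n_0}+2)$ steps.

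So the exit point $y$ satisfies
$$u_{n_*}(v)\le U(v)\le e^{-cL}U(y).$$
Continue to apply (14) from $(y,n(y))$, now raising the level by one at each step until it reaches $n_*$. We stay within distance $L+2k^{n_*}\le2L$ of $v$, and we end at a vertex $w$ with $U(y)\le u_{n_*}(w)$. ∎

## 6. Proof of Theorem 1

### Part (b)

First keep the assumptions of Section 5. Let $r=d(x,y)$ be large, put $L=\lfloor r/7\rfloor$, and write $u=u_{n_*}$. Apply Lemma 8 to $x,y$. Apply Lemma 7 to all pairs $(x,w)$ with $w\in B(y,2L)$, and to all pairs $(y,w)$ with $w\in B(x,2L)$. The total exceptional probability is at most $Ce^{-c\log^2r}$.

Take an eigenfunction. By symmetry, suppose that (11) holds at $y$, with the maximum attained at $w$. Then
$$|\psi(x)\psi(y)|\,u(x)\le CL\,|\psi(x)|\,u(y)\le CLe^{-cL}|\psi(x)|\,u(w)\le C^2L^2e^{-cL}u(x).$$
If $u(x)>0$, we divide by it. If $u(x)=0$, then $\psi$ vanishes on $\Sigma(X)$ for some $X$ containing $x$ but not $y$. In that case $1_X\psi$ solves the eigenvalue equation, and simplicity gives $\psi(x)\psi(y)=0$. In both cases,
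$$|\psi(x)\psi(y)|\le e^{-c\,d(x,y)}. \tag{16}$$

*Summing over eigenfunctions.* By polynomial growth, with probability at least $1-Ce^{-c\log^2r}$ the bound (16) holds for all eigenfunctions and all $y$ with $d(x,y)\ge r$. Let $\tau_s(\psi)$ be the norm of $\psi$ on $\{d(x,\cdot)\ge s\}$. Then $|\psi(x)|\tau_s(\psi)\le Ce^{-cs}$ for all $s\ge r$.

Let $s(\psi)$ be the least $s\ge r$ with $\|\psi\|^2_{B(x,s)}\ge\frac12$. At most $2|B(x,s)|$ members of an orthonormal basis have $s(\psi)=s$. For these, $\tau_r\le2\tau_s$, since either $s=r$ or $\tau_s\ge\frac12$. Hence
$$Q_I(x,y)\le\sum_\psi|\psi(x)|\,\tau_r(\psi)\le C\sum_{s\ge r}|B(x,s)|e^{-cs}\le Ce^{-c'r}. \tag{17}$$

*Removing the assumptions.* For general $H_0$ and $\mu$, put
$$H^{(p)}=1_{\Lambda_p}H_01_{\Lambda_p}+V+\omega/p .$$
Here the finite sets $\Lambda_p$ increase to $\Gamma$, and the $\omega_y$ are new independent variables, uniform on $[0,1]$. For large $p$, the probability that a site is active is bounded below. So (17) and its probability bound hold for $H^{(p)}$ with constants independent of $p$.

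The operators $H^{(p)}$ converge to $H$ on finitely supported functions, which form a core. So $f(H^{(p)})\to f(H)$ strongly for $f\in C_c(\mathbb R)$. Let $J$ be the interior of $I$. The supremum defining $Q_J$ may be taken over $f\in C_c(J)$, and therefore $Q_J\le\liminf_pQ_I^{(p)}$. Fatou's lemma gives the bound in (b) for $J$.

Every admissible $E_0$ thus lies in an open interval on which this bound holds. Let $\mathcal E$ be the complement of the union of these intervals. It is closed and countable, and it is empty if $\operatorname{supp}\mu$ is uncountable. A compact set disjoint from $\mathcal E$ is covered by finitely many of the intervals. The moment bound follows from $Q_I\le1$ and polynomial growth.

### Part (c)

Fix $E$ and $x$. Let $\rho(V)$ be the supremum of $|\psi(x)|^2$ over the unit ball of $\ker(H-E)$. Let $\rho_0(V)\le\rho(V)$ be the same supremum over finitely supported $\psi$. These are the diagonal entries at $x$ of two nested orthogonal projections. So it suffices to show that $\rho=\rho_0$ almost surely, for every $x$.

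Suppose some $\psi\in\ker(H-E)$ has $\psi(y)\ne0$, and change $V_y$ to any other value. Pairing the new eigenvalue equation with $\psi$ shows that the new eigenspace is exactly $\{\phi\in\ker(H-E):\phi(y)=0\}$.

Let $X=N_n(x)$ and $\Sigma=\Sigma(X)$. Let $V'$ be an independent copy of $V$, and let $V^F$ be $V$ with its values on $F$ replaced by those of $V'$. Given $V$, the probability that $V'\ne V$ at every site of $\Sigma$ is at least $\theta^{2k}$, where $\theta=1-\sup_v\mu(\{v\})>0$.

On that event, change sites of $\Sigma$ one at a time, always choosing a site where the current eigenspace does not vanish. We reach a set $F\subset\Sigma$ such that the eigenspace for $V^F$ is
$$\{\phi\in\ker(H-E):\phi|_\Sigma=0\}.$$
For $\phi$ in this space, $1_X\phi$ is a finitely supported element of $\ker(H-E)$. Hence $\rho(V^F)\le\rho_0(V)$, and
$$\theta^{2k}\,\mathbb E(\rho-\rho_0)\le\sum_{F\subset\Sigma}\mathbb E|\rho(V)-\rho(V^F)| .$$
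The sum has at most $4^k$ terms. It tends to zero as $n\to\infty$, because $\rho$ is an $L^1$ limit of functions of finitely many coordinates, and $\Sigma$ eventually avoids any finite set.

### Part (a)

Cover $\mathbb R\setminus\mathcal E$ by countably many of the intervals $J$. By (b) and the Borel–Cantelli lemma, almost surely $Q_J(x,\cdot)$ decays exponentially for every such $J$ and every $x$.

The orbit $\{e^{-\mathrm itH}1_J(H)\delta_x\}_{t\in\mathbb R}$ is then precompact. By the RAGE theorem, a vector with precompact orbit lies in the pure point subspace. Since $\mathcal E$ is countable, $H$ has pure point spectrum.

For an eigenvalue $E\notin\mathcal E$, the vectors $1_{\{E\}}(H)\delta_x$ span a dense subspace of the eigenspace. They decay exponentially, being bounded by $Q_J(x,\cdot)$. For the countably many $E\in\mathcal E$, part (c) gives a dense subspace of finitely supported eigenfunctions. Gram–Schmidt orthogonalization in each eigenspace uses only finite linear combinations, so it yields the required basis. ∎

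## References

- [AGKW] M. Aizenman, F. Germinet, A. Klein, S. Warzel, *On Bernoulli decompositions for random variables, concentration bounds, and spectral localization*, Probab. Theory Related Fields 143 (2009).
- [AM] M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. 157 (1993).
- [CGGK] J. T. Cox, A. Gandolfi, P. Griffin, H. Kesten, *Greedy lattice animals I: upper bounds*, Ann. Appl. Probab. 3 (1993).
- [CKM] R. Carmona, A. Klein, F. Martinelli, *Anderson localization for Bernoulli and other singular potentials*, Comm. Math. Phys. 108 (1987).
- [DK] H. von Dreifus, A. Klein, *A new proof of localization in the Anderson tight binding model*, Comm. Math. Phys. 124 (1989).
- [DS] J. Ding, C. Smart, *Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice*, Invent. Math. 219 (2020).
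- [G] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunisian J. Math. 4 (2022).
- [H] O. Hurtado, *Localization for heavy-tailed Anderson models*, arXiv:2505.09079.
- [KLS] A. Klein, J. Lacroix, A. Speis, *Localization for the Anderson model on a strip with singular potentials*, J. Funct. Anal. 94 (1990).
- [LLZ] L. Li, S. Liu, L. Zhang, *Localization near the edge for the lattice Anderson–Bernoulli model in general dimension*, arXiv:2609.30209.
- [LZ] L. Li, L. Zhang, *Anderson–Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle*, Duke Math. J. 171 (2022).
- [MZ] S. Molchanov, L. Zheng, *Cluster expansion of the resolvent for the Schrödinger operator on non-percolating graphs with applications to Simon–Spencer type theorems and localization*, J. Spectr. Theory 7 (2017), 733–770.
- [S] C. Sabot, *Electrical networks, symplectic reductions, and application to the renormalization map of self-similar lattices*, Proc. Sympos. Pure Math. 72, Part 1 (2004).
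- [SS] B. Simon, T. Spencer, *Trace class perturbations and the absence of absolutely continuous spectra*, Comm. Math. Phys. 125 (1989).
- [SWZ] L. Shou, W. Wang, S. Zhang, *Edge localization and Lifshitz tails for graphs with Ahlfors regular volume growth*, arXiv:2604.01584.
- [T] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
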